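\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mv}{\mathbf{v}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\sgn}{sgn}

\title{Equipartitions of a single mass by many hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Delta(1,k)$ be the least dimension in which every mass can be cut into $2^k$ equal parts by $k$ hyperplanes. We prove that $\Delta(1,k)$ is asymptotic to $2^k/k$, matching the lower bound of Avis. This determines, for a set of dimensions $d$ of density one, the exact number of hyperplanes by which every mass in $\R^d$ can be equipartitioned. The proof uses Euler classes in Lubin--Tate theories whose height grows with $k$.
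\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How many hyperplanes can one place in $\R^d$ so that all of their orthants carry the same share of a given mass?

Here a \emph{mass} is a non-zero finite Borel measure which vanishes on all affine hyperplanes, and $k$ hyperplanes \emph{equipartition} it if their $2^k$ orthants have equal measure. Gr\"unbaum \cite{Gru} asked in 1960 whether $k=d$ is always possible. The answer is yes for $d\leq 3$ by Hadwiger \cite{Had}, no for $d\geq 5$ by Avis \cite{Avi}, and no for $d=4$ by recent work of Sober\'on \cite{Sob}. What remains is to find the correct relation between $k$ and $d$. Following Ramos \cite{Ram}, we write $\Delta(j,k)$ for the least $d$ such that any $j$ masses in $\R^d$ are simultaneously equipartitioned by some $k$ hyperplanes. Gr\"unbaum's problem is the case $j=1$.

Since $k$ hyperplanes cut the moment curve into at most $kd+1$ arcs, we have $\Delta(1,k)\geq (2^k-1)/k$ \cite{Avi}. Repeated use of the ham sandwich theorem gives $\Delta(1,k)\leq 2^{k-1}$, and for one mass the cohomological bound of Mani-Levitska, Vre\'cica and \v{Z}ivaljevi\'c \cite{MVZ} is the same. Results on a small number of hyperplanes improve the constant. For example, the work of Blagojevi\'c, Frick, Haase and Ziegler \cite{BFHZ1} yields $\Delta(1,k)\leq\Delta(2^{k-2},2)=\frac38 2^k$ for $k\geq 3$; see \cite{BFHZ2} for a review. All published upper bounds that we know of are constant multiples of $2^k$, and so leave a gap of order $k$.

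We close this gap (Theorem \ref{thm:orthogonal} is a more general version):

\begin{thm}\label{thm:main}
For all $k\geq 100$ we have
\[ \frac{2^k-1}{k}\ \leq\ \Delta(1,k)\ \leq\ \left\lceil\frac{2^k}{k-4\log_2k-68}\right\rceil. \]
In particular, $\Delta(1,k)\sim 2^k/k$ as $k\to\infty$.
\end{thm}

We do not determine $\Delta(1,k)$ exactly, and the formula conjectured by Ramos is known to fail in general \cite{Sob,Fri}. The theorem does, however, give an exact answer to the opening question in almost every dimension.

\begin{cor}\label{cor:density}
Let $\kappa(d)$ be the largest $k$ such that every mass in $\R^d$ is equipartitioned by some $k$ hyperplanes, and let $\kappa_0(d)$ be the largest $k$ with $2^k-1\leq kd$. Then $\kappa_0(d)-1\leq\kappa(d)\leq\kappa_0(d)$ for all large $d$, and $\kappa(d)=\kappa_0(d)$ for all $d$ outside a set of density zero.
\end{cor}

Thus $\kappa(d)=\log_2d+\log_2\log_2d+O(1)$, whereas the earlier bounds guarantee only $\log_2d+O(1)$ hyperplanes. The hyperplanes can moreover be chosen pairwise orthogonal, a variant studied in \cite{Sim,Mus}.

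\subsection{Euler classes and statement of results}

Let $s\geq 2$ and $A=C_2^s$, and let $U$ be the sum of the $2^s-1$ non-trivial real characters of $A$. The group $A$ acts on $(S^d)^s$ through the antipodal maps of the factors. Theorem \ref{thm:main} follows from a Borsuk--Ulam theorem.

\begin{thm}[Section \ref{sec:BU}]\label{thm:BU}
Let $d,j\geq 1$. If there is an $A$-map $(S^d)^s\to S(U^{\oplus j})$, then
\[ d\leq\frac{2^s-1}{s}\bigl(j+33s^3+33s\log_2j\bigr). \]
\end{thm}

The essential point is that the error in the parentheses is \emph{polynomial in the rank} $s$. To treat one mass, we first cut it into $j=2^{k-s}$ pieces and then apply the theorem to the remaining $s$ hyperplanes. This reaches $2^k/k$ only if $s\sim k$, so the error has to be negligible already when $j=2^{o(s)}$. An estimate for each fixed $s$ with unspecified constants would give no more than $\Delta(1,k)=o(2^k)$.

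For $T\subseteq[s]=\{1,\dots,s\}$ we set
\[ \ell_T=\sum_{l\in T}x_l,\qquad h=\prod_{T\neq\varnothing}\ell_T\in\Z[x_1,\dots,x_s]. \]
Modulo $2$, the polynomial $h$ is the Euler class of $U$, and the index method of \cite{FH,MVZ} looks for monomials of $h^j$ with odd coefficient and small exponents. If $j$ is a power of $2$, every monomial with odd coefficient has an exponent $2^{s-1}j$, so nothing is gained. Our first step makes even coefficients usable.

\begin{thm}[Section \ref{sec:trade}]\label{thm:criterion}
If there is an $A$-map $(S^{2m-1})^s\to S(U^{\oplus 2n})$, then for every $c\geq 0$
\[ h^{n+3c}\in(2^{c+1},x_1^m,\dots,x_s^m)\subseteq\Z[x_1,\dots,x_s]. \]
\end{thm}

The idea behind this comes from the work of Hausmann and Meier on equivariant Lazard rings \cite[Sections 5.3 and 6]{HM}. They divide the Euler class of the $p$th power of a circle character by the Euler classes of all twists of that character. The quotients $\mv_i$ lift the classical $v_i$ and form a regular sequence over a torus. We carry out this division in Lubin--Tate theory of height $s$, where the $\mv_i$ cut out Drinfeld's ring of level structures \cite[\S4]{Dri}. In that ring, $2$ is a unit multiple of the Euler class of $U\otimes\mathbb{C}$. So a factor of $2$ does not kill an obstruction, and only costs a few copies of $U$. For products of two projective spaces, such an exchange of powers of $2$ for dimension goes back to Astey \cite{Ast} and Davis \cite{Dav}.

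The second step supplies a suitable coefficient. We call an exponent $b\in\Z^s$ \emph{central} if $|b_l-b_{l'}|\leq s^22^{s-1}$ for all $l,l'$.

\begin{thm}[Section \ref{sec:central}]\label{thm:central}
Let $n\geq s^3$ and $c=s(4s+\lceil\log_2n\rceil)$. Then there is a central exponent $b$ such that the coefficient of $x^b$ in $h^n$ is not divisible by $2^c$.
\end{thm}

This is a quantitative $2$-adic relative of the theorem of Duistermaat and van der Kallen \cite{DK} on constant terms of powers. Its proof imitates, modulo $2^c$, a weight argument in Monsky--Washnitzer cohomology \cite{MW}. It uses the description of the cohomology of an arrangement complement by logarithmic forms, due to Arnold and Brieskorn \cite{Bri}, and the logarithmic growth of denominators under integration, as in \cite{Ked}. We prove the versions we need directly, because their dependence on $s$ matters.

\section{Euler classes for elementary abelian $2$-groups}

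This section is devoted to Theorem \ref{thm:criterion}. From now on $\delta=2^s-1$ denotes the degree of $h$, and $x$ abbreviates $x_1,\dots,x_s$ in polynomial and power series rings.

\subsection{Dividing the $2$-series}

Let $E$ be the Lubin--Tate spectrum of the Honda formal group of height $s$ over $\F_2$. It is an even periodic $E_\infty$-ring \cite{GH} with $E_0=\Z_2[[u_1,\dots,u_{s-1}]]$. We choose the coordinate whose formal group law $F$ is obtained from the universal $2$-typical one by sending the Araki generator $v_i$ to $u_i$, where $u_0=2$, $u_s=1$ and $u_i=0$ for $i>s$. By \cite[A2.2.4]{Rav},
\[ [2](y)=u_0y+_Fu_1y^2+_F\dots+_Fu_sy^{2^s}. \]
We grade all power series rings by $\Z/\delta$, with coordinates in degree $1$ and $u_i$ in degree $1-2^i$. Then $F$ is homogeneous of degree $1$. We write $e_T$ for the formal sum of the $x_l$ with $l\in T$.

The next result is due to Drinfeld \cite{Dri}. We give the proof by division as in \cite{HM}, since it also keeps track of the grading.

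\begin{prop}\label{prop:level}
There are $\Z/\delta$-graded rings $D_0=E_0,D_1,\dots,D_s$ and homogeneous series $\mv_i\in D_i[[y]]$ with $D_{i+1}=D_i[[x_{i+1}]]/(\mv_i(x_{i+1}))$ such that, for $0\leq i\leq s$:
\begin{enumerate}
\item $D_i$ is a complete regular local ring with regular parameters $x_1,\dots,x_i,u_i,\dots,u_{s-1}$, and $D_i/(x_1,\dots,x_i)=E_0/(u_0,\dots,u_{i-1})$.
\item We have $[2](x_l)=0$ in $D_i$ for $l\leq i$.
\item We have $[2](y)=\mv_i(y)\prod_{T\subseteq[i]}(y-e_T)$, and $\mv_i(0)\equiv u_i$ modulo $(x_1,\dots,x_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
Parts 1 and 2 hold for $i=0$. Assume that they hold for $i$. The $e_T$ with $T\subseteq[i]$ are roots of $[2](y)$ by Part 2. They are pairwise distinct, because $e_T\equiv\ell_T$ modulo the square of the maximal ideal. As $D_i$ is a domain, we can divide $[2](y)$ by the factors $y-e_T$ one after another. The quotient $\mv_i$ is unique and therefore homogeneous. Modulo $(x_1,\dots,x_i)$ we get $y^{2^i}\mv_i(y)=u_iy^{2^i}+\cdots$, which proves Part 3.

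If $i<s$, it follows that $\mv_i(x_{i+1})$ can replace $u_i$ among the regular parameters of $D_i[[x_{i+1}]]$. This gives Part 1 for $i+1$. Part 2 follows because $\mv_i(y)$ divides $[2](y)$.
\end{proof}

We set $D=D_s$. Its maximal ideal is $\mm=(x_1,\dots,x_s)$ and its residue field is $\F_2$.

\begin{cor}\label{cor:presentation}
There is an isomorphism $D\cong\Z_2[[x]]/(2-\hat h)$, where $\hat h-h$ is a sum of monomials of degrees $2\delta,3\delta,\dots$. For $T\neq\varnothing$ the class $e_T$ has a lift $\hat e_T$ such that $\hat e_T-\ell_T$ is a sum of monomials of degrees $1+\delta,1+2\delta,\dots$.
\end{cor}

\begin{proof}
The map $\Z_2[[x]]\to D$ is surjective and preserves the $\Z/\delta$-grading. The element $e_T-\ell_T$ lies in $\mm^2$ and is homogeneous of degree $1$. We lift it to $(x)^2$ and take the homogeneous component of that degree. This gives $\hat e_T$.

Comparing linear terms in Part 3 of Proposition \ref{prop:level} for $i=s$ shows that $2$ is a unit multiple of $\prod_{T\neq\varnothing}e_T$. Every unit is congruent to $1$ modulo $\mm$, so $2-h\in\mm^{\delta+1}$. This element is homogeneous of degree $0$, and lifting it in the same way gives $\hat h$. Finally, $\Z_2[[x]]/(2-\hat h)$ is a regular local ring of dimension $s$, hence a domain. Its surjection onto the $s$-dimensional ring $D$ is therefore injective.
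\end{proof}

\subsection{The obstruction}

\begin{prop}\label{prop:obstruction}
If there is an $A$-map $(S^{2m-1})^s\to S(U^{\oplus 2n})$, then $\prod_{T\neq\varnothing}e_T^n$ vanishes in $D/(x_1^m,\dots,x_s^m)$.
\end{prop}

\begin{proof}
Let $R=E^{B\T^s_+}$, an even periodic $E_\infty$-ring with $\pi_0R=E_0[[x]]$. Here $x_l$ is the Euler class of the $l$th coordinate character $\tau_l$ of the torus $\T^s$. The kernel $I$ of $\pi_0R\to D/(x_1^m,\dots,x_s^m)$ is generated by a regular sequence $w_1,\dots,w_{2s}$, consisting of lifts of $\mv_0(x_1),\dots,\mv_{s-1}(x_s)$ followed by the $x_l^m$. Hence the $R$-module
\[ Q=R/w_1\wedge_R\dots\wedge_RR/w_{2s} \]
has $\pi_0Q=\pi_0R/I$. Since $\pi_1(R/w_i)=0$, an $R$-linear self-map of $R/w_i$ is determined up to homotopy by its value on $1$. So $w_i$ acts by the null map on $R/w_i$. It follows that every element of $I$ acts by the null map on $Q$.

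Let $Z$ be a space over $B\T^s$, and let $V$ be the complex vector bundle on $Z$ associated to a $\T^s$-representation. The Thom isomorphism gives a cofiber sequence of $R$-modules
\[ E^{Z_+}\xrightarrow{\ e(V)\ }E^{Z_+}\longrightarrow E^{S(V)_+}. \]
If $e(V)\in I$, then every $R$-linear map $E^{Z_+}\to Q$ extends to $E^{S(V)_+}$. Now $\prod_lS(\tau_l^{\otimes2})=\T^s/A$. Thus $Y=(S^{2m-1})^s/A$ is homotopy equivalent to the iterated sphere bundle over $B\T^s$ of the representations $\tau_l^{\otimes 2}$ and $\tau_l^{\oplus m}$. Their Euler classes $[2](x_l)$ and $x_l^m$ lie in $I$. Therefore $\pi_0R\to\pi_0Q$ factors through $E^0(Y)$.

The representation $W=\bigoplus_{T\neq\varnothing}\bigotimes_{l\in T}\tau_l$ restricts to the real $A$-representation $U^{\oplus2}$. So the given map is a nowhere zero section of $W^{\oplus n}$ over $Y$. The Euler class $\prod e_T^n$ then vanishes in $E^0(Y)$, and hence in $\pi_0Q$.
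\end{proof}

\subsection{Trading powers of $2$ for Euler classes}\label{sec:trade}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Put $\hat e=\prod_{T\neq\varnothing}\hat e_T$. By Corollary \ref{cor:presentation} and Proposition \ref{prop:obstruction}, we have $\hat e^n=(2-\hat h)q$ for some $q$ in the ring $\Z_2[x]/(x_1^m,\dots,x_s^m)$. This ring is torsion-free and $\hat h$ is nilpotent in it. So, after inverting $2$,
\[ q=\sum_{i\geq0}2^{-i-1}\hat e^n\hat h^i. \]
We take the component of polynomial degree $\delta(n+c)$, to which only the terms with $i\leq c$ contribute. Multiplying by $2^{c+1}$, we find that
\[ f:=\sum_{r=0}^c2^r\,\bigl[\hat e^n\hat h^{c-r}\bigr]_{\delta(n+c)}\ \in\ (2^{c+1},x_1^m,\dots,x_s^m)\subseteq\Z_2[x]. \]

Each of $\hat e_T/\ell_T$ and $\hat h/h$ has the form $1+\sum_{r\geq1}a_r$, where $a_r\in h^{-r}\Z_2[x]$ is homogeneous of degree $\delta r$. Series of this form are closed under products. Hence $[\hat e^n\hat h^{c-r}]_{\delta(n+c)}$ lies in $h^{n+c-r}\cdot h^{-r}\Z_2[x]$, and
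\[ f=h^{n+c}\sum_{r=0}^cg_r\,(2/h^2)^r\qquad\text{with }g_r\in\Z_2[x],\quad g_0=1. \]
Choose $g'_0,\dots,g'_c\in\Z_2[x]$ such that $(\sum g_rt^r)(\sum g'_rt^r)\equiv1$ modulo $t^{c+1}$. Then $f'=h^{2c}\sum g'_r(2/h^2)^r$ is a polynomial, and $ff'\equiv h^{n+3c}$ modulo $2^{c+1}\Z_2[x,h^{-1}]$. Since $h$ is not a zero divisor modulo $2^{c+1}$, this congruence holds in $\Z_2[x]$. Thus $h^{n+3c}$ lies in the required ideal over $\Z_2$. This is a divisibility condition on its coefficients, so it also holds over $\Z$.
\end{proof}

\section{Differential forms on arrangement complements}

In this section we set up the tool for bounding valuations of coefficients. It is a double complex of differential forms with a distinguished class $\gamma$. We show that $\gamma$ cannot become a boundary modulo a high power of $2$ unless one uses forms with very many poles. Throughout we fix $c\geq1$ and work over $\Lambda=\Z/2^c$.

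\subsection{Flags and sizes}

A \emph{flag} $F$ of length $q\geq0$ is a chain $S_1\subsetneq\dots\subsetneq S_q$ of non-empty proper subsets of $[s]$. Its \emph{blocks} are $S_1,\ S_2\setminus S_1,\ \dots,\ [s]\setminus S_q$, in this order. The empty flag has the single block $[s]$. The \emph{denominators} of $F$ are the forms $\ell_T$ with $T$ a non-empty subset of a block. They are non-zero divisors in $\Lambda[x]$.

\begin{defi}
We invert the denominators of $F$ in the algebra of polynomial differential forms on $\Lambda[x]$, and give all $x_l$ and $\dd x_l$ weight $1$. Let $\Omega_F^*$ be the part of weight $0$. An element of $\Omega^*_F$ has \emph{size at most $N$} if it is a sum of fractions $\nu/(z_1\cdots z_b)$ with $b\leq N$, where the $z_a$ are denominators and $\nu$ is a polynomial form of weight $b$.
\end{defi}

Size is subadditive under products, and $\dd$ raises it by at most $1$. A polynomial that is congruent modulo $2$ to a unit is itself a unit. We need a quantitative form of this.

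\begin{lemma}\label{lem:geometric}
Let $z_1,\dots,z_b$ be denominators, and let $g_a\equiv z_a^\epsilon\pmod 2$ be homogeneous polynomials of degree $\epsilon\in\{1,2\}$. Then $1/(g_1\cdots g_b)$ is a sum of fractions with polynomial numerator and at most $\epsilon(b+c)$ denominators, all of them among the $z_a$.
\end{lemma}

\begin{proof}
Write $g_a=z_a^\epsilon-2\rho_a$, so that $1/g_a=\sum_{i\geq0}(2\rho_a)^i/z_a^{\epsilon(i+1)}$. In the product of these series, a term vanishes as soon as its indices add up to at least $c$.
\end{proof}

\subsection{Specialization and Frobenius}

Suppose that $S\notin F$ and that $F\cup\{S\}$ is a flag. We substitute $tx_l$ for $x_l$ and $t\,\dd x_l$ for $\dd x_l$ whenever $l\notin S$. A denominator $\ell_T$ becomes $\ell_{T\cap S}+t\ell_{T\setminus S}$, whose lowest non-zero coefficient is a denominator of $F\cup\{S\}$. We therefore obtain a map of differential graded algebras $\Omega^*_F\to\Omega^*_{F\cup\{S\}}((t))$, where $\dd t=0$. Taking the coefficient of $t^0$ defines the \emph{specialization}
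\[ \spe_S\colon\Omega^*_F\longrightarrow\Omega^*_{F\cup\{S\}}. \]
The \emph{Frobenius} $\sigma$ is the endomorphism of the differential graded $\Lambda$-algebra $\Omega_F^*$ induced by $x_l\mapsto x_l^2$. It is well defined because $\sigma(\ell_T)\equiv\ell_T^2\pmod 2$. Both $\spe_S$ and $\sigma$ commute with $\dd$ and fix constants.

\begin{lemma}\label{lem:operators}
\begin{enumerate}
\item If $\alpha$ has size at most $N$, then $\spe_S\alpha$ has size at most $2N$, and $\sigma\alpha$ has size at most $2N+2c$.
\item We have $\sigma\spe_S=\spe_S\sigma$.
\item If $S\subsetneq S'$ are not in $F$ and $F\cup\{S,S'\}$ is a flag, then $\spe_S\spe_{S'}=\spe_{S'}\spe_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
After the substitution, a fraction with at most $N$ denominators has a pole of order at most $N$ in $t$. So only terms of total order at most $N$ in the geometric series for the factors $(\ell_{T\cap S}+t\ell_{T\setminus S})^{-1}$ contribute to the coefficient of $t^0$. Each order adds one denominator. This gives the bound for $\spe_S$, and the bound for $\sigma$ is Lemma \ref{lem:geometric}.

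The expansion of $\sigma\alpha$ arises from that of $\alpha$ by applying $\sigma$ to the coefficients and replacing $t$ by $t^2$. This proves Part 2.

For Part 3 we make both substitutions at once, with variables $t$ and $t'$. Then $\ell_T$ becomes
\[ \ell_{T\cap S}+t\,\ell_{T\cap(S'\setminus S)}+tt'\,\ell_{T\setminus S'}, \]
which is a monomial in $t,t'$ times an invertible power series. Hence $\alpha$ has an expansion in $\Omega^*_{F\cup\{S,S'\}}[[t,t']][(tt')^{-1}]$. This ring embeds into both rings of iterated Laurent series, so both composites extract the coefficient of $t^0t'^0$.
\end{proof}

\subsection{Integration with bounded denominators}

\begin{prop}\label{prop:poincare}
Let $\alpha\in\Omega^i_F$ be closed and of size at most $N$, and let $L$ be an integer with $2^L\geq N+sc$. Then
\[ 2^L\alpha=\lambda+\dd\theta, \]
where $\theta$ has size at most $N+sc$, and $\lambda$ is a $\Lambda$-linear combination of products of $i$ forms $\dd z/z$ with $z$ a denominator. For $i=0$ this says that $2^L\alpha$ is constant.
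\end{prop}

\begin{proof}
We first decompose the complex. Let $Z_l$ be the set of denominators $\ell_T$ with $\max T=l$. Let $\mathcal{O}_l$ be $\Lambda[x_1,\dots,x_l]$ with $Z_1,\dots,Z_l$ inverted. For distinct $\ell_T,\ell_{T'}\in Z_l$, the difference involves only $x_1,\dots,x_{l-1}$. It is congruent modulo $2$ to the denominator $\ell_{T\triangle T'}$, so it is a unit in $\mathcal{O}_{l-1}$. By partial fractions, $\mathcal{O}_l$ is free over $\mathcal{O}_{l-1}$ on the $x_l^a$ with $a\geq0$ and the $z^{-a}$ with $z\in Z_l$ and $a\geq1$. Let $K_l$ be the complex with $\Lambda$-basis
\[ x_l^a,\quad x_l^a\,\dd x_l\quad(a\geq0),\qquad z^{-a},\quad z^{-a}\,\dd z\quad(z\in Z_l,\ a\geq1). \]
Since $\dd z-\dd x_l$ involves only earlier variables, multiplication identifies the de Rham complex of $\mathcal{O}_l$ with the tensor product of that of $\mathcal{O}_{l-1}$ and $K_l$. Hence $\Omega^*_F$ is the weight $0$ part of $K_1\otimes\dots\otimes K_s$.

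Next we claim that $\alpha$ is a linear combination of products of basis elements with at most $N+sc$ denominators in total. We treat the variables in the order $x_s,\dots,x_1$. Given a fraction in $x_1,\dots,x_l$, we apply
\[ \frac1{zz'}=\frac1{z-z'}\Bigl(\frac1{z'}-\frac1z\Bigr) \]
until the denominator of each term involves at most one member $z$ of $Z_l$, possibly to a high power. We then write the numerator in the variables $x_1,\dots,x_{l-1},z$ and cancel powers of $z$. Terms without a pole along $z$ are rewritten in terms of $x_l$. None of this increases the number of linear factors in a denominator. Finally, Lemma \ref{lem:geometric} replaces the factors $z-z'$ by denominators in the earlier variables, adding at most $c$ factors. Each term is now a fraction in $x_1,\dots,x_{l-1}$ times a basis element of $K_l$. The claim follows after $s$ such steps.

The complex $K_l$ is a direct sum. One summand $K_l^0$ is spanned by $1$ and the $\dd z/z$ and has zero differential. The others are two-term complexes
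\[ \Lambda\cdot z^a\xrightarrow{\ a\ }\Lambda\cdot z^{a-1}\dd z \]
of weight $a\neq0$. We decompose $\alpha$ according to the tensor products of these summands. Every component is closed. The component in $K_1^0\otimes\dots\otimes K_s^0$ gives $\lambda$.

Every other non-zero component $\alpha'$ has a tensor factor of some weight $a\neq0$. The weights of the factors add up to zero, and by the claim the negative ones add up to at least $-(N+sc)$. Thus $|a|\leq2^L$, and so $2^L/a\in\Z_{(2)}$. The map $z^{a-1}\dd z\mapsto z^a$ on this factor induces a null-homotopy $H$ of multiplication by $a$, and $H$ does not increase the number of denominators. Hence $2^L\alpha'=\dd\bigl((2^L/a)H\alpha'\bigr)$ has a primitive of the required size.
\end{proof}

Up to the same power of $2$, Frobenius acts on closed $i$-forms modulo exact ones as multiplication by $2^i$:

\begin{cor}\label{cor:weights}
Let $\alpha\in\Omega^i_F$ be closed and of size at most $N$, where $N\geq5sc$ and $2^L\geq2N$. Then $2^L(\sigma-2^i)\alpha$ has a primitive of size at most $3N$.
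\end{cor}

\begin{proof}
Write $2^L\alpha=\lambda+\dd\theta$ as above. The form $(\sigma-2^i)\theta$ has size at most $2(N+sc)+2c\leq3N$, so it remains to treat $\lambda$.

For a denominator $z$ we have $\sigma(z)=z^2(1+2\rho)$ with $\rho$ of size at most $2$. Therefore
\[ \sigma\Bigl(\frac{\dd z}z\Bigr)=2\,\frac{\dd z}z+\dd g,\qquad g=\sum_{r\geq1}(-1)^{r-1}\frac{2^r}{r}\rho^r. \]
The number $2^r/r$ has $2$-adic valuation at least $r/2$. So only terms with $r<2c$ occur, and $g$ has size at most $4c$. Multiplying out, $(\sigma-2^i)\lambda$ is a linear combination of products of $i$ closed $1$-forms of size at most $4c+1$, at least one of which is of the form $\dd g$. Replacing one such factor by $g$ gives, up to sign, a primitive of size at most $s(4c+1)\leq N$.
\end{proof}

\subsection{Staircases}

Let $C^{q,i}$ be the direct sum of the $\Omega^i_F$ over all flags of length $q$. We define $\partial\colon C^{q-1,i}\to C^{q,i}$ at the flag $F=(S_1\subsetneq\dots\subsetneq S_q)$ by
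\[ (\partial\beta)_F=\sum_{a=1}^q(-1)^{a-1}\spe_{S_a}\beta_{F\setminus\{S_a\}}. \]
By Lemma \ref{lem:operators} we have $\partial^2=0$, and the maps $\partial$, $\dd$ and $\sigma$ commute. Let $\gamma\in C^{s-1,0}$ be equal to $1$ at the flag $[1]\subsetneq\dots\subsetneq[s-1]$ and $0$ at all other flags.

\begin{defi}
A \emph{staircase with value $v\in\Lambda$} is a sequence of elements $\beta_q\in C^{q,s-2-q}$ for $0\leq q\leq s-2$ such that
\[ \dd\beta_0=0,\qquad\dd\beta_q=\partial\beta_{q-1}\quad(q\geq1),\qquad\partial\beta_{s-2}=v\gamma. \]
It has size at most $N$ if all components of all $\beta_q$ do.
\end{defi}

\begin{prop}\label{prop:staircase}
Suppose that there is a staircase with value $1$ and size at most $N$, where $N\geq5sc$. If $2^L\geq2\cdot8^{s-2}N$, then $c\leq(s-1)L$.
\end{prop}

\begin{proof}
We remove the terms of the staircase one at a time. Let $0\leq q\leq s-3$. Suppose that we have a staircase with value $v$ and size at most $N'=8^qN$ in which $\beta_0,\dots,\beta_{q-1}$ vanish. Then $\beta_q$ consists of closed forms of degree $i=s-2-q\geq1$. Put $\Phi=2^L(\sigma-2^i)$. By Corollary \ref{cor:weights}, we have $\Phi\beta_q=\dd\theta$ with $\theta$ of size at most $3N'$. Define
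\[ \beta'_r=0\quad(r\leq q),\qquad\beta'_{q+1}=\Phi\beta_{q+1}-\partial\theta,\qquad\beta'_r=\Phi\beta_r\quad(r>q+1). \]
Then $\dd\beta'_{q+1}=\Phi\partial\beta_q-\partial\dd\theta=0$ and $\partial\beta'_{q+1}=\Phi\partial\beta_{q+1}$. So this is again a staircase. Its size is at most $8N'$ by Lemma \ref{lem:operators}. Its value is $2^L(1-2^i)v$, and $1-2^i$ is a unit.

After $s-2$ steps only $\beta_{s-2}$ is left, and the value is a unit multiple of $2^{(s-2)L}$. The components of $\beta_{s-2}$ are now closed functions. By Proposition \ref{prop:poincare}, $2^L\beta_{s-2}$ has constant components. Thus $2^{(s-1)L}\gamma=\partial\beta$ for some $\beta$ with constant components.

Flags of length $s-1$ correspond to orderings of $[s]$. We add up the components of $\partial\beta$, weighted by the signs of these orderings. Each flag of length $s-2$ has exactly two extensions. The new set occupies the same position in both, and the two orderings differ by a transposition. So the weighted sum is zero. It also equals $2^{(s-1)L}$, which therefore vanishes in $\Z/2^c$.
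\end{proof}

\section{Central coefficients}\label{sec:central}

We now prove Theorem \ref{thm:central} by showing that a staircase exists if all central coefficients of $h^n$ vanish in $\Lambda$. We assume throughout that $n\geq s^3$, and we put $B=2^{s-1}$.

\subsection{Truncated forms}

For $b\in\R^s$ and $S\subseteq[s]$ write $b(S)=\sum_{l\in S}b_l$. Let $M(S)=2^s-2^{s-|S|}$, the number of subsets of $[s]$ that meet $S$. The exponents of $h=\sum_wh_wx^w$ lie in the convex polytope
\[ P=\{w\in\R^s\mid w([s])=\delta\text{ and }w(S)\leq M(S)\text{ for all }S\}. \]
All coordinates of points of $P$ lie between $1$ and $B$.

By a \emph{form of order $a$} we mean an element of $\Omega^*_\varnothing$ written as
\[ \omega=h^{-a}\sum_{b\in aP\cap\Z^s}x^b\alpha_b, \]
where the $\alpha_b$ lie in the exterior algebra over $\Lambda$ on the $\dd x_l/x_l$. For given $a\geq1$ the $\alpha_b$ are unique, and we call the $b$ with $\alpha_b\neq0$ the \emph{exponents} of $\omega$. Identifying a vector $b$ with $\sum b_l\,\dd x_l/x_l$, we have
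\begin{equation}\label{eq:d}
\dd\omega=h^{-a-1}\sum_{b,w}h_w\,x^{b+w}\,(b-aw)\wedge\alpha_b,
\end{equation}
which is a form of order $a+1$.

\begin{construction}
Let $\omega_0=1=h^{-n}h^n$, regarded as a form of order $n$. For $i=1,\dots,s-1$, let $\eta_i$ be the form of order $n+i-1$ obtained from $\omega_{i-1}$ by deleting all terms with $b_i<b_{i+1}$. Let $\omega_i=\dd\eta_i$, regarded as a form of order $n+i$.
\end{construction}

\begin{lemma}\label{lem:support}
If $b$ is an exponent of $\omega_i$, then any two of $b_1,\dots,b_{i+1}$ differ by at most $\binom{i+1}2B$.
\end{lemma}

\begin{proof}
We show by induction on $i$ that $|b_l-b_{l+1}|\leq(i-l+1)B$ for $l\leq i$. For $l<i$ this follows from \eqref{eq:d} and the induction hypothesis.

For $l=i$, note that the coefficient of $x^b$ in $\dd\eta_i$ depends only on the coefficients of $\eta_i$ at the points $b-w$ with $w\in P$. If $b_i-b_{i+1}<-B$, these all vanish. If $b_i-b_{i+1}>B$, they agree with those of $\omega_{i-1}$, which is closed. In both cases $b$ is not an exponent of $\omega_i$.
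\end{proof}

\begin{cor}\label{cor:top}
If all central coefficients of $h^n$ vanish in $\Lambda$, then $\omega_{s-1}=0$.
\end{cor}

\begin{proof}
Suppose that $b$ is an exponent of $\omega_{s-1}$. By \eqref{eq:d} we can write $b=b'+w^1+\dots+w^{s-1}$, where $b'$ is an exponent of $\omega_0$ and all $w^a$ lie in $P$. By Lemma \ref{lem:support}, the coordinates of $b'$ differ by at most $(\binom s2+s-1)B\leq s^2B$. So $b'$ is central, a contradiction.
\end{proof}

\subsection{Restriction to faces}

For a flag $F$, let $h_F$ be the sum of the terms of $h$ with $w(S)=M(S)$ for all $S\in F$. Then $h_F=\prod_{T\neq\varnothing}\ell_{T'}$, where $T'$ is the intersection of $T$ with the first block that it meets. In particular $h_F$ is a product of denominators of $F$. For a form $\omega$ of order $a$ we set
\[ \omega|_F=h_F^{-a}\sum_{b\,:\ b(S)=aM(S)\text{ for all }S\in F}x^b\alpha_b\ \in\ \Omega^*_F. \]
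This form has size at most $a\delta$, because all coordinates of $b$ are positive.

Under the substitution defining $\spe_S$, both the numerator and the denominator of $\omega|_F$ become divisible by $t^{a(\delta-M(S))}$. Cancelling this power and setting $t=0$ shows that
\[ \spe_S(\omega|_F)=\omega|_{F\cup\{S\}}. \]
Consequently $\dd(\omega|_F)=(\dd\omega)|_F$.

For $0\leq i\leq s-1$ let $F_i$ be the flag $[i+1]\subsetneq\dots\subsetneq[s-1]$ of length $s-1-i$. The sets that can be added to $F_i$ are the non-empty proper subsets of $[i+1]$.

\begin{lemma}\label{lem:faces}
Let $1\leq i\leq s-1$ and $\varnothing\neq S\subsetneq[i+1]$. Then $\eta_i|_{F_i\cup\{S\}}$ equals $\omega_{i-1}|_{F_{i-1}}$ if $S=[i]$, and it is zero otherwise.
\end{lemma}

\begin{proof}
Put $a=n+i-1$ and $u=|S|$, and let $b\in aP$ satisfy $b(S)=aM(S)$. The inequalities for $S\cup\{l\}$ and $S\setminus\{l'\}$ give
\[ b_l\leq a2^{s-u-1}\quad(l\notin S),\qquad b_{l'}\geq a2^{s-u}\quad(l'\in S). \]
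If $S=[i]$, then $b_i>b_{i+1}$. So no term on this face is deleted in passing from $\omega_{i-1}$ to $\eta_i$, which proves the first claim.

Otherwise there is some $l\in[i]\setminus S$. Choose $l'\in S$ with $b_{l'}\geq aM(S)/u$. Then
\[ b_{l'}-b_l\ \geq\ \frac{a2^s}{u}\Bigl(1-\frac{u+2}{2^{u+1}}\Bigr)\ \geq\ \frac{n2^s}{4s}\ \geq\ \frac{s^2B}2. \]
On the other hand, an exponent of $\eta_i$ is an exponent of $\omega_{i-1}$ with $b_{i+1}\leq b_i$. By Lemma \ref{lem:support} it satisfies $b_{l'}-b_l\leq\binom i2B<s^2B/2$. Hence $\eta_i$ has no exponent on this face.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:central}]
Let $r=\lceil\log_2n\rceil$ and $L=4s+r$, so that $c=sL$. Suppose that all central coefficients of $h^n$ are divisible by $2^c$.

For $1\leq i\leq s-1$, let $\beta_{s-1-i}$ be equal to $\eta_i|_{F_i}$ at the flag $F_i$ and zero at all other flags. By Corollary \ref{cor:top} we have $\dd\beta_0=\omega_{s-1}=0$. By Lemma \ref{lem:faces}, the only non-zero component of $\partial\beta_{s-1-i}$ is $\omega_{i-1}|_{F_{i-1}}$. Its sign is positive because $[i]$ is the first member of $F_{i-1}$. Thus $\partial\beta_{s-1-i}$ equals $\dd\beta_{s-i}$ if $i\geq2$, and it equals $\gamma$ if $i=1$. So the $\beta_q$ form a staircase with value $1$.

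Its size is at most $\delta(n+s)\leq N:=2^{s+4+r}$. Moreover,
\[ 5sc=20s^3+5s^2r\leq(20+5s^2)n\leq N\qquad\text{and}\qquad2\cdot8^{s-2}N=2^{L-1}. \]
Proposition \ref{prop:staircase} now gives $sL\leq(s-1)L$, which is absurd.
\end{proof}

\section{Equipartitions}

It remains to combine the two estimates and to translate the outcome into geometry.

\subsection{Proof of the Borsuk--Ulam theorem}\label{sec:BU}

\begin{proof}[Proof of Theorem \ref{thm:BU}]
We set
\[ \varepsilon=s^3+s\log_2j,\qquad n=\lceil j/2\rceil+\lceil15\varepsilon\rceil,\qquad c=s(4s+\lceil\log_2n\rceil). \]
Since $\varepsilon\leq s^3j$, we have $s^3\leq n\leq32s^3j$. As $4s+6+3\log_2s\leq5s^2$ for $s\geq2$, it follows that
\[ 3c\leq3s(4s+6+3\log_2s+\log_2j)\leq15\varepsilon. \]
Hence $n\geq\lceil j/2\rceil+3c$.

Let $m=\lceil d/2\rceil$. The given map restricts to an $A$-map $(S^{2m-1})^s\to S(U^{\oplus2\lceil j/2\rceil})$. By Theorem \ref{thm:criterion}, $h^n$ lies in $(2^c,x_1^m,\dots,x_s^m)$. The central exponent $b$ provided by Theorem \ref{thm:central} must therefore have a coordinate $b_l\geq m$. The coordinates of $b$ add up to $\delta n$, so $m\leq\delta n/s+s^22^{s-1}$. We conclude that
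\[ d\leq2m\leq\frac\delta s\,(2n+2s^3)\leq\frac\delta s\,(j+3+30\varepsilon+2s^3)\leq\frac\delta s\,(j+33\varepsilon).\qedhere \]
\end{proof}

\subsection{Cutting in two stages}

The upper bound of Theorem \ref{thm:main} is the case $j=1$ of the next result. The reduction to fewer hyperplanes and more masses in its proof is the one used by Hadwiger \cite{Had} and Ramos \cite{Ram}.

\begin{thm}\label{thm:orthogonal}
Let $k\geq100$, $j\geq1$ and
\[ d\geq\frac{2^kj}{k-4\log_2k-68}. \]
Then any $j$ masses in $\R^d$ are simultaneously equipartitioned by $k$ pairwise orthogonal hyperplanes.
\end{thm}

\begin{proof}
Put $r=\lceil4\log_2k\rceil$, $s=k-r$ and $J=2^rj$. Then $J\geq k^4$, and $s>67$ and $s\geq k/2$. In particular $d\geq2^kj/k\geq J$. To a point $p=(a,a_0)\in S^d\subseteq\R^d\times\R$ we associate the affine function $f_p(y)=\langle a,y\rangle+a_0$. Its zero set has measure zero for every mass. So all integrals below depend continuously on their parameters, by dominated convergence.

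We choose the first $r$ hyperplanes one at a time. Suppose that $i<r$ of them have been chosen, cutting each mass into $2^i$ equal pieces. Consider the integrals of $\sgn f_p$ over these $2^ij$ pieces, together with the inner products of $a$ with the $i$ normal vectors. They define an odd map $S^d\to\R^{2^ij+i}$. Since $2^ij+i\leq J\leq d$, it has a zero by the classical Borsuk--Ulam theorem. At a zero, $f_p$ takes both signs, so $a\neq0$ and we have found the next hyperplane.

Let $\mu_1,\dots,\mu_J$ be the resulting pieces and $n_1,\dots,n_r$ the normal vectors. For a point $(p_1,\dots,p_s)\in(S^d)^s$ with linear parts $a_1,\dots,a_s\in\R^d$, consider the numbers
\[ \int\prod_{l\in T}\sgn f_{p_l}\,\dd\mu_i\quad(T\neq\varnothing,\ i\leq J),\qquad\langle a_l,n_i\rangle\quad(l\leq s,\ i\leq r),\qquad\langle a_l,a_{l'}\rangle\quad(l<l'). \]
Each of them transforms by a non-trivial character of $A$, and each character occurs at most $J+r$ times. So they define an $A$-map $(S^d)^s\to U^{\oplus(J+r)}$. At a zero of this map, Fourier inversion on $A$ shows that all $2^s$ sign patterns of $(f_{p_1},\dots,f_{p_s})$ have the same measure under each $\mu_i$. In particular all $a_l$ are non-zero, and we obtain the remaining $s$ hyperplanes.

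Suppose that there is no zero. Each of $r$, $s^3$ and $s\log_2(J+r)$ is at most $J/k$; for the last one we use $\log_2(2J)\leq\sqrt J\leq J/k^2$. Theorem \ref{thm:BU} then gives
\[ d<\frac{2^s}{s}\,J\Bigl(1+\frac{67}k\Bigr)\leq\frac{2^kj}{s-67}\leq\frac{2^kj}{k-4\log_2k-68}, \]
contrary to the assumption on $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
Put $a_k=(2^k-1)/k$ and $b_k=2^k/(k-4\log_2k-68)$. Then $a_{k+1}/a_k\to2$ and $b_k/a_k\to1$. Let $d$ be large and $k=\kappa_0(d)$, so that $a_k\leq d<a_{k+1}$. The bound of Avis gives $\kappa(d)\leq k$. Since $d\geq a_k\geq b_{k-1}$, Theorem \ref{thm:orthogonal} gives $\kappa(d)\geq k-1$. It also gives $\kappa(d)=k$ unless $a_k\leq d<b_k$. The interval $[a_k,b_k)$ contains $o(a_k)$ integers, and the $a_k$ grow geometrically. So the exceptional dimensions have density zero.
\end{proof}

\end{document}
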